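\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Hom}{Hom}

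\begin{document}

\title[On a lower bound for the Ihara constant $A(3)$]
{On a lower bound for the Ihara constant $A(3)$ from the $\ell$-adic Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Ihara constant $A(q)$ is the upper limit of the number of rational points divided by the genus, over curves over $\F_q$ of growing genus. We prove that $A(3)\geq 2/3$. The previous record was $0.496074\ldots$, and the Drinfeld--Vl\u{a}du\c{t} upper bound is $0.732050\ldots$. Our tower is cut out by the $\ell$-adic Fourier transform of a representation attached to a cusp form on $\GL_2$ over $\F_3(x)$.
\end{abstract}

\maketitle

\section{Introduction}

All curves in this paper are smooth, projective and geometrically irreducible. Write $N_q(g)$ for the largest number of rational points on a curve of genus $g$ over $\F_q$. The growth of this number with $g$ is recorded by the \emph{Ihara constant}
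\[
A(q)=\limsup_{g\to\infty}\frac{N_q(g)}{g}.
\]
Drinfeld and Vl\u{a}du\c{t} \cite{DV83} showed that $A(q)\leq\sqrt q-1$, and equality holds for square $q$ \cite{Iha81,TVZ82}. No other value of $A(q)$ is known. When $q$ is not prime, recursive towers give strong lower bounds \cite{BBGS15}. For small primes, the records have come from Serre's class field towers, which are shown to be infinite by the Golod--Shafarevich inequality.

We construct towers over a prime field in a different way, as the fields cut out by Fourier transforms of $\ell$-adic representations. In the following criterion, $D_v$ and $I_v$ are the decomposition group and the inertia group of a place $v$. Slopes are recalled in Section \ref{secfourier}.

\begin{theorem}\label{thmtower}
Let $p$ be an odd prime, let $\ell\neq p$ be a prime, and let $V$ be an $\ell$-adic representation of the absolute Galois group of $\F_p(x)$ that is unramified outside $\F_p\cup\{\infty\}$. Assume the following.
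\begin{enumerate}
\item[(a)] For each $a\in\F_p$, the group $D_a$ acts on $V/V^{I_a}$ by a one-dimensional tame character. This character is independent of $a$ when the completion at $a$ is identified with $\F_p((t))$ by $t=x-a$.
\item[(b)] We have $V^{I_\infty}\neq0$, and the nonzero slopes of $V$ at $\infty$, with multiplicity, are $1/2,1/2$.
\item[(c)] Over $\overline{\F}_p(x)$, the trivial character is neither a subrepresentation nor a quotient of $V$.
\end{enumerate}
Then the projectivized Fourier transform of $V$ cuts out an infinite extension of the rational function field, and
\[
A(p)\geq\frac{2}{2p-3}.
\]
\end{theorem}

The criterion is of interest for $p=3$. The delicate hypothesis is (a), because it involves Frobenius elements as well as inertia. We satisfy it with a twist of the adjoint representation of a suitable cusp form on $\GL_2$, and this gives our main result.

\begin{theorem}\label{thmA3}
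\[
A(3)\geq\frac23.
\]
\end{theorem}

The genera of our curves are not confined to a sparse sequence.

\begin{theorem}\label{thmdense}
Let $\varepsilon>0$. For every sufficiently large $n$ there is a curve over $\F_3$ of genus at most $n$ with at least $(2/3-\varepsilon)n$ rational points.
\end{theorem}

Earlier lower bounds for $A(3)$ include $62/163$ by Niederreiter and Xing, $8/17$ by Temkine and by Angl\`es and Maire, and $12/25$ by Aitken and Hajir; see the survey \cite{Bee22} for references. Building on Kuhnt's work on class field towers over wildly ramified extensions, Duursma and Mak \cite{DM13} obtained
\[
A(3)\geq0.492876\ldots.
\]
Recently Ma, Xing and Xing \cite{MXX26} reported a gap in the example behind this bound, and refined the method by means of the Zassenhaus filtration to prove
\[
A(3)\geq0.496074\ldots.
\]
Theorem \ref{thmA3} closes more than two thirds of the gap between this value and $\sqrt3-1=0.732050\ldots$. We do not decide whether $A(3)=\sqrt3-1$. The papers \cite{DM13,MXX26} also treat $A(2)$, about which we make no claim.

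Two of the ideas that we use have well-known precedents. Towers cut out by projective $\ell$-adic representations, in which a place splits because its Frobenius acts as a scalar, occur in the work of Ihara \cite{Iha83} and of Frey, Kani and V\"olklein \cite{FKV99}. Automorphic forms on the projective line with a simple supercuspidal component in the sense of \cite{GR10} were studied by Gross and by Heinloth, Ng\^o and Yun \cite{HNY13}.

Section \ref{sectower} explains how the limit of a tower is estimated from its ramification groups. In Section \ref{secfourier} we find these groups for a Fourier transform, and in Section \ref{secrep} we produce the representation $V$ for $p=3$. The three theorems are proved in Section \ref{secA3}.

\section{Towers with bounded ramification}\label{sectower}

We use the language of function fields, and write $N(K)$ and $g(K)$ for the number of rational places and the genus of $K$. Let $k$ be a function field with constant field $\F_q$, and let $L/k$ be a Galois extension with group $G$. For a place $v$ of $k$, let $G_v\subseteq G$ be a decomposition group, and let $G_v^u$ $(u\geq0)$ be its ramification groups in the upper numbering. Thus $G_v^0$ is the inertia group. With the convention $1/\infty=0$, put
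\[
\delta_v(L/k)=1-\frac1{\abs{G_v^0}}+\int_0^\infty\Bigl(1-\frac1{\abs{G_v^u}}\Bigr)\,du.
\]
The following estimate is standard.

\begin{prop}\label{proplimit}
Let $L/k$ be an infinite Galois extension, unramified outside a finite set $S$, with $\delta_v(L/k)<\infty$ for all $v\in S$. Suppose that $k$ has a rational place $w$ for which $G_w=G_w^0$ has finite order $e$. Put
\[
\gamma=g(k)-1+\frac12\sum_{v\in S}\delta_v(L/k)\deg v.
\]
Then every finite extension $K/k$ inside $L$ has constant field $\F_q$ and satisfies
\begin{equation}\label{eqnNg}
N(K)\geq[K:k]/e,\qquad g(K)-1\leq\gamma\,[K:k].
\end{equation}
Moreover $\gamma>0$ and $A(q)\geq1/(e\gamma)$.
\end{prop}

\begin{proof}
The places of $K$ above $w$ have residue field $\F_q$ and ramification index at most $e$. This gives the constant field and the first inequality.

By the Hurwitz formula, $(g(K)-1)/[K:k]$ does not decrease when $K$ is enlarged. For the second inequality we may therefore assume that $K/k$ is Galois, with group $H$. The different exponent of a place above $v$ is $\sum_{i\geq0}(\abs{H_{v,i}}-1)$ in the lower numbering. After passing to the upper numbering this becomes $\abs{H_v^0}\,\delta_v(K/k)$; see \cite[Chapter IV]{Ser79}. Hence the different has degree $[K:k]\sum_v\delta_v(K/k)\deg v$. As $H_v^u$ is a quotient of $G_v^u$, we have $\delta_v(K/k)\leq\delta_v(L/k)$, and the Hurwitz formula gives the second inequality.

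Finally let $[K:k]\to\infty$. Then $N(K)\to\infty$, so $g(K)\to\infty$ by the Weil bound. The last two assertions now follow from \eqref{eqnNg}.
\end{proof}

\section{Local monodromy of the Fourier transform}\label{secfourier}

\subsection{Slopes and the Fourier transform}

Write $\fG_k$ for the absolute Galois group of a function field $k$. For a place $v$, let $D_v\supseteq I_v\supseteq P_v$ be the decomposition, inertia and wild inertia groups in $\fG_k$. An \emph{$\ell$-adic representation} is a continuous finite-dimensional representation over $\Ql$ that is defined over a finite extension of $\mathbb{Q}_\ell$.

The group $P_v$ acts on such a representation $V$ through a finite quotient. There is a canonical $D_v$-stable decomposition $V=\bigoplus_{s\geq0}V(s)$ in which $V(0)=V^{P_v}$, while for $s>0$ the space $V(s)$ has no nonzero $D_v^s$-invariants and is fixed by $D_v^u$ for all $u>s$. The numbers $s$, with multiplicities $\dim V(s)$, are the \emph{slopes} of $V$ at $v$. Their sum is the Swan conductor. It is an integer, also for representations of $I_v$ alone. The Artin conductor is the Swan conductor plus $\dim V/V^{I_v}$. See \cite[Chapter 1]{Kat88}.

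Fix a nontrivial character $\psi$ of $\F_p$, and let $\CL_\psi(f)$ be the corresponding rank one sheaf, or Galois character, of the covering $y^p-y=f$. Let $V$ be an $\ell$-adic representation of $\fG_{\F_p(x)}$ unramified outside $\F_p\cup\{\infty\}$. We view it as a lisse sheaf on the open set $j:\mathbf{A}^1\setminus\F_p\hookrightarrow\mathbf{A}^1$ of the $x$-line. Its \emph{Fourier transform} is the sheaf
\[
\CF=R^1\mathrm{pr}_{2!}\bigl(\mathrm{pr}_1^*j_*V\otimes\CL_\psi(xz)\bigr)
\]
on the $z$-line over $\F_p$. We denote its geometric generic fibre by $W$. This is an $\ell$-adic representation of $\fG_{\F_p(z)}$. The local groups of $\F_p(z)$ are written $D'_v,I'_v,P'_v$.

We need the following results of Laumon and Katz.

\begin{prop}[Laumon, Katz]\label{propLK}
Assume that all slopes of $V$ at $\infty$ are less than $1$, and that over $\overline{\F}_p(x)$ no character $\CL_\psi(bx)$, $b\in\overline{\F}_p$, is a subrepresentation or a quotient of $V$.
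\begin{enumerate}
\item The representation $W$ is unramified outside $0$ and $\infty$.
\item There is an isomorphism of representations of $D'_\infty$
\[
W\cong\bigoplus_{a\in\F_p}\Phi(V/V^{I_a})\otimes\CL_\psi(az).
\]
Here $V/V^{I_a}$ is regarded as a Galois representation of $\F_p((t))$ through $t=x-a$, and $\Phi$ is the local Fourier transform of type $(0,\infty')$. The functor $\Phi$ does not depend on $a$, and it preserves the dimension of tame representations.
\item There is an isomorphism $W/W^{I'_0}\cong\Psi(V|_{I_\infty})$ of representations of $I'_0$, where $\Psi$ is the local Fourier transform of type $(\infty,0')$. The functor $\Psi$ is exact and takes the trivial character to the trivial character. For integers $r\geq1$ and $s\geq0$, it takes a representation of dimension $r+s$ with all slopes $s/(r+s)$ to one of dimension $r$ with all slopes $s/r$.
\end{enumerate}
\end{prop}

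\begin{proof}
The second assumption says that $j_*V$ is a Fourier sheaf in Katz's sense. Hence so is $\CF$, and in particular the stalk of $\CF$ at $0$ is $W^{I'_0}$. For this and for (1), see \cite[\S\S8.2, 8.5]{Kat88} or \cite[\S7.3]{Kat90}. Part (3) is \cite[7.4.3--7.4.4]{Kat90}, which rests on \cite[\S2.3.2 and Th\'eor\`eme 2.4.3]{Lau87}.

Part (2) is the principle of stationary phase \cite[2.3.3.1 and 2.4.3]{Lau87}; see also \cite[\S\S1.3--1.7]{AS10}. Laumon proves it over an arbitrary perfect field, so the isomorphism respects the whole decomposition group. The place $x=\infty$ contributes nothing because no slope exceeds $1$. On the henselization at $a$, the sheaf $j_*V$ is an extension of $j_!(V/V^{I_a})$ by a lisse sheaf, and lisse sheaves contribute nothing either.
\end{proof}

For the rest of this section $V$ satisfies the hypotheses of Theorem \ref{thmtower}. Then Proposition \ref{propLK} applies. Indeed, $\CL_\psi(bx)$ is excluded by (c) if $b=0$, and by (b) if $b\neq0$, since it then has slope $1$ at $\infty$.

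\subsection{The place at infinity}

\begin{prop}\label{propinf}
An element of $D'_\infty$ acts on $W$ as a scalar if and only if it lies in the kernel of $\CL_\psi(z)$.
\end{prop}

\begin{proof}
By (a), the $p$ representations $\Phi(V/V^{I_a})$ are one and the same character $\Lambda$ of $D'_\infty$. Therefore
\[
W|_{D'_\infty}\cong\Lambda\otimes\bigl(1\oplus\CL_\psi(z)\oplus\cdots\oplus\CL_\psi(z)^{p-1}\bigr).\qedhere
\]
\end{proof}

\subsection{The place zero}

Local class field theory gives a surjection
\[
P'_0\longrightarrow(1+z\F_p[[z]])/(1+z^2\F_p[[z]])\cong\F_p.
\]
Let $Q$ be its kernel. It contains the ramification groups $(D'_0)^u$ for all $u>1$, and it depends neither on $\ell$ nor on $V$.

\begin{prop}\label{propzero}
The group $Q$ acts trivially on $W$, and the image of $I'_0$ in $\PGL(W)$ is infinite.
\end{prop}

\begin{proof}
By (b), $V|_{I_\infty}=V(0)\oplus V(1/2)$ with $\dim V(1/2)=2$. By Proposition \ref{propLK}(3), the quotient $W/W^{I'_0}$ is the sum of a tame representation and a character of slope $1$. So the slope decomposition of $W$ at $0$ is $W(0)\oplus W(1)$, with $\dim W(1)=1$. The group $D'_0$ acts on $W(1)$ by a character of Artin conductor $2$, and such a character is trivial on $Q$. This proves the first assertion.

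As $V^{I_\infty}\neq0$ and $\Psi$ is exact, $W/W^{I'_0}$ contains a nonzero vector fixed by $I'_0$. Lift it to $w\in W$. Since $w\notin W^{I'_0}$, there is $\sigma\in I'_0$ with $\sigma w=w+w'$ and $0\neq w'\in W^{I'_0}$. For $n\geq1$ we get $\sigma^nw'=w'$ and $\sigma^nw=w+nw'$, so $\sigma^n$ is not a scalar.
\end{proof}

\section{A representation with prescribed ramification}\label{secrep}

In this section $k=\F_3(x)$, and $\omega$ is the quadratic character of the extension $k(\sqrt{x^3-x})/k$. We regard $\omega$ both as a Galois character and as an idele class character. It is tamely ramified at the four rational places and unramified elsewhere. Our aim is the following.

\begin{theorem}\label{thmrho}
For every prime $\ell\neq3$ there is a two-dimensional $\ell$-adic representation $\rho$ of $\fG_k$ with these properties.
\begin{enumerate}
\item[(i)] It is unramified outside $\F_3\cup\{\infty\}$, and $\det\rho=\omega$.
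\item[(ii)] Its Artin conductor at each $a\in\F_3$ is $1$.
\item[(iii)] Its restriction to $D_\infty$ is irreducible with Artin conductor $3$.
\item[(iv)] It is not induced from either of the fields $E_\pm=k(\sqrt{\pm(x^3-x)})$.
\end{enumerate}
\end{theorem}

We will find at least $21$ representations satisfying (i)--(iii), and show that at most $16$ of them violate (iv).

\subsection{A space of cusp forms}

Let $\A$ be the adele ring of $k$, let $\CO_v$ be the ring of integers of $k_v$, and put $\varpi=1/x$. We fix an isomorphism $\Ql\cong\mathbb{C}$. Let
\[
U=\begin{pmatrix}1+\varpi\CO_\infty&\CO_\infty\\ \varpi\CO_\infty&1+\varpi\CO_\infty\end{pmatrix},\qquad
\CK_\infty=k_\infty^*U\subset\GL_2(k_\infty).
\]
Define a character of $\CK_\infty$ by
\[
\theta_\infty(cu)=\omega_\infty(c)\,\psi(\beta+\gamma\bmod\varpi)
\qquad\text{for }c\in k_\infty^*,\quad u=\mat{\alpha}{\beta}{\varpi\gamma}{\delta}\in U.
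\]
Conjugation by $\Pi=\mat{0}{1}{\varpi}{0}$ exchanges $\alpha$ with $\delta$ and $\beta$ with $\gamma$. So it preserves $\CK_\infty$ and $\theta_\infty$.

For $a\in\F_3$, let $\CK_a\subset\GL_2(\CO_a)$ consist of the matrices that are upper triangular modulo $x-a$, and let $\theta_a$ be $\omega_a$ evaluated on the lower right entry. At all other places let $\CK_v=\GL_2(\CO_v)$ and $\theta_v=1$. Put $\CK=\prod_v\CK_v$ and $\theta=\prod_v\theta_v$, and define
\[
\CA=\{\varphi:\GL_2(k)\backslash\GL_2(\A)\to\mathbb{C}\ \mid\ \varphi(g\kappa)=\theta(\kappa)\varphi(g)\text{ for all }\kappa\in\CK\}.
\]
We have $\A^*=k^*\cdot(k_\infty^*\prod_{v\neq\infty}\CO_v^*)$, and $\theta$ agrees with $\omega$ on the second factor. Hence every $\varphi\in\CA$ has central character $\omega$.

\begin{lemma}\label{lemcusp}
Every $\varphi\in\CA$ is a cusp form.
\end{lemma}

\begin{proof}
Let $B$ be the group of upper triangular matrices and $N$ its unipotent radical. The constant term $\varphi_N(g)=\int_{N(k)\backslash N(\A)}\varphi(ng)\,dn$ is left invariant under $N(\A)$ and transforms by $\theta$ under $\CK$ on the right.

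Let $g\in\GL_2(\A)$ and $w=\mat0110$. By the Iwasawa and Bruhat decompositions, $g_\infty=bw^iu$ with $b\in B(k_\infty)$, $i\in\{0,1\}$ and $u\in U$. Put $n_0=\mat{1}{\varpi^i}{0}{1}$. Then $w^{-i}n_0w^i$ lies in $U$, and $\theta_\infty$ takes the value $\psi(1)\neq1$ on it. The element $n=bn_0b^{-1}$ of $N(k_\infty)$ satisfies $g^{-1}ng=u^{-1}w^{-i}n_0w^iu$. Thus
\[
\varphi_N(g)=\varphi_N(ng)=\psi(1)\varphi_N(g),
\]
and $\varphi_N(g)=0$.
\end{proof}

\begin{lemma}\label{lemdim}
We have $\dim\CA\geq42$.
\end{lemma}

\begin{proof}
Let $\CK'=\CK_\infty\times\prod_{v\neq\infty}\GL_2(\CO_v)$, so that $\CK'/\CK=\mathbf{P}^1(\F_3)^3$. Let $\Gamma=\GL_2(k)\cap\CK'$. An element of $\Gamma$ lies in $\GL_2(\F_3[x])$, so its determinant is a nonzero constant. It therefore lies in $\CO_\infty^*U$, and its entries are constants. This shows that
\[
\Gamma=\{\pm\mat{1}{b}{0}{1}: b\in\F_3\}.
\]
The group $\Gamma/\{\pm1\}$ has order $3$ and fixes exactly one of the $64$ points of $\mathbf{P}^1(\F_3)^3$. So it has $21$ free orbits. Choose representatives $g_1,\ldots,g_{21}\in\CK'$ for them.

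An equation $hg_i\kappa=g_j$ with $h\in\GL_2(k)$ and $\kappa\in\CK$ forces $h\in\Gamma$, and hence $i=j$ and $h=\kappa=\pm1$. Moreover $\theta(-1)=\omega(-1)=1$. Therefore the function $hg_i\kappa\mapsto\theta(\kappa)$ on $\GL_2(k)g_i\CK$, extended by zero, is a well-defined element of $\CA$, and these $21$ functions have disjoint supports.

On all of these supports the idele $\det g$ has even degree. Right translation by $\Pi$ preserves $\CA$, and it gives $21$ further functions supported where this degree is odd.
\end{proof}

\subsection{Induced representations}

\begin{lemma}\label{leminduced}
Let $E$ be $E_+$ or $E_-$. Up to isomorphism, at most $8$ representations satisfying \textup{(i)--(iii)} are induced from $E$.
\end{lemma}

\begin{proof}
The field $E$ has genus one, and its rational places are the four places ramified over $k$. Its class number is therefore $4$. Let $\fP$ be its place above $\infty$.

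Suppose that $\rho=\Ind_E^k\lambda$ satisfies (i)--(iii), and view $\lambda$ as an idele class character of $E$. At a place ramified in $E/k$, the Artin conductor of $\rho$ is one more than that of $\lambda$. At the other places $\lambda$ is unramified, because $\rho$ is. So the conductor of $\lambda$ is exactly $2\fP$. Also $\det\rho$ is the product of $\lambda|_{\A^*}$ and the quadratic character of $E/k$, so (i) determines $\lambda|_{\A^*}$. It follows that all the possible $\lambda$ lie in a single coset of the character group of
\[
C=\A_E^*\Big/\Bigl(E^*\,\A^*\,(1+\fP^2)\prod_{w\neq\fP}\CO_w^*\Bigr).
\]

Let $C_0$ be the image of $\CO_{\fP}^*$ in $C$. As $\F_3^*\subset k_\infty^*$, it is a quotient of $(1+\fP)/(1+\fP^2)$, and so it has order $1$ or $3$. The group $C/C_0$ is the divisor class group of $E$ modulo the class of $2\fP$, which has order $4\cdot2=8$. If $C_0=1$, the coset has $8$ elements. Otherwise it has $24$ elements, and exactly one third of them are trivial on $1+\fP$. In both cases at most $16$ have conductor $2\fP$. Each $\rho$ is irreducible, so it is induced from two distinct conjugate characters $\lambda$. The lemma follows.
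\end{proof}

\subsection{Proof of Theorem \ref{thmrho}}

\begin{proof}
\textbf{(Step 1: Decompose the space $\CA$.)} The space of cusp forms with central character $\omega$ is a direct sum of pairwise nonisomorphic irreducible representations $\pi=\bigotimes_v\pi_v$ \cite{JL70}. By Lemma \ref{lemcusp}, $\CA$ is the direct sum of the spaces $\pi\cap\CA$. Each of these is the tensor product of the $\theta_v$-eigenspaces of $\CK_v$ in $\pi_v$. Suppose that $\pi\cap\CA\neq0$.

If $v$ is not rational, then $\pi_v$ is unramified and the eigenspace is a line.

If $a\in\F_3$, then $\pi_a$ has conductor at most $1$. Its central character is ramified, so the conductor is exactly $1$. The eigenspace is then the line of new vectors \cite[Theorem 1]{Cas73}.

At $\infty$ the eigenspace is $\Hom(\cInd_{\CK_\infty}^{\GL_2(k_\infty)}\theta_\infty,\pi_\infty)$, by Frobenius reciprocity. Since $\Pi^2=\varpi$, the group $\CK_\infty$ has index $2$ in $\CK_\infty\langle\Pi\rangle$, and $\theta_\infty$ has two extensions to the larger group. The compact induction of each extension is a simple supercuspidal representation: it is irreducible and supercuspidal of conductor $3$ (see \cite{KL15}, or \cite[Proposition 5.3]{Kni23}). The representation $\cInd\theta_\infty$ is the direct sum of these two. So $\pi_\infty$ is supercuspidal of conductor $3$, and the eigenspace has dimension at most $2$.

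Thus $\dim(\pi\cap\CA)\leq2$. By Lemma \ref{lemdim}, at least $21$ representations $\pi$ have $\pi\cap\CA\neq0$.

\textbf{(Step 2: Pass to Galois representations.)} We use the Langlands correspondence for $\GL_2$ over function fields, which is due to Drinfeld, in the form given in \cite[Th\'eor\`eme VI.9 and Corollaire VII.5]{Laf02}. It is a bijection between cuspidal representations $\pi$ with central character of finite order and irreducible two-dimensional $\ell$-adic representations $\rho$ of $\fG_k$, ramified at finitely many places, with determinant of finite order. It agrees with the local correspondence at every place. In particular, $\det\rho$ is the central character of $\pi$, the Artin conductor of $\rho$ at $v$ is the conductor of $\pi_v$, and $\rho|_{D_v}$ is irreducible if $\pi_v$ is supercuspidal.

Step 1 therefore gives at least $21$ nonisomorphic representations satisfying (i)--(iii). By Lemma \ref{leminduced}, at most $8+8=16$ of them fail to satisfy (iv).
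\end{proof}

\section{A new lower bound for $A(3)$}\label{secA3}

\subsection{The tower, and the proof of Theorem \ref{thmtower}}\label{subsectower}

Let $V$ be as in Theorem \ref{thmtower}, and let $W$ be the generic fibre of its Fourier transform. Put $k'=\F_p(z)$. Let $L$ be the fixed field of the kernel of $\fG_{k'}\to\PGL(W)$, and let $G=\Gal(L/k')$. The extension $L/k'$ is unramified outside $0$ and $\infty$ by Proposition \ref{propLK}(1), and it is infinite by Proposition \ref{propzero}.

By Proposition \ref{propinf}, the local extension at $\infty$ is the extension of $\F_p((1/z))$ given by $y^p-y=z$. This is totally ramified of degree $p$, with its only jump at $u=1$. Hence $G_\infty=G_\infty^0$ has order $p$, and
\begin{equation}\label{eqninf}
\delta_\infty(L/k')=2-\frac2p.
\end{equation}
By Proposition \ref{propzero}, the group $Q$ has trivial image in $G$. Hence $\abs{G_0^u}\leq p$ for $0<u\leq1$, and $G_0^u=1$ for $u>1$. This gives
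\begin{equation}\label{eqnzero}
\delta_0(L/k')\leq2-\frac1p.
\end{equation}
We apply Proposition \ref{proplimit} with $w=\infty$ and $e=p$. By \eqref{eqninf} and \eqref{eqnzero},
\begin{equation}\label{eqngamma}
\gamma\leq-1+\frac12\Bigl(4-\frac3p\Bigr)=\frac{2p-3}{2p}.
\end{equation}
Therefore $A(p)\geq1/(p\gamma)\geq2/(2p-3)$, which is Theorem \ref{thmtower}. \qed

\subsection{The case $p=3$}

Let $k$ and $\omega$ be as in Section \ref{secrep}. For a representation $\rho$, write $\Ad\rho$ for the representation on its endomorphisms of trace zero.

\begin{prop}\label{propV}
Let $\rho$ be as in Theorem \ref{thmrho}. Then $V=\Ad\rho\otimes\omega$ satisfies the hypotheses of Theorem \ref{thmtower} for $p=3$.
\end{prop}

\begin{proof}
By (i), $V$ is unramified outside $\F_3\cup\{\infty\}$.

(a) Let $a\in\F_3$. By (ii), $\rho$ is tame at $a$ and $\rho^{I_a}$ is a line. As $\det\rho=\omega$, a generator of tame inertia has eigenvalues $1$ and $-1$. The two eigenlines are stable under $D_a$, so $\rho|_{D_a}=\mu_a\oplus\mu_a^{-1}\omega_a$ for some unramified character $\mu_a$. Using $\omega_a^2=1$, we find
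\begin{equation}\label{eqnVa}
V|_{D_a}=\omega_a\oplus\mu_a^2\oplus\mu_a^{-2}.
\end{equation}
Thus $V/V^{I_a}=\omega_a$, whatever $\mu_a$ may be. For $t=x-a$ we have $x^3-x=t^3-t$. So for all three values of $a$, the character $\omega_a$ is that of the extension $\F_3((t))(\sqrt{t^3-t})$.

(b) By (iii), $\rho^{I_\infty}=0$ and the Swan conductor of $\rho$ at $\infty$ is $1$. Irreducibility forces both slopes to be $1/2$. The group $P_\infty$ acts through a finite $3$-group, whose irreducible representations have odd dimension, and it acts with determinant $1$. So $\rho|_{P_\infty}=\eta\oplus\eta^{-1}$ for a nontrivial character $\eta$ of odd order, and
\[
V|_{P_\infty}=1\oplus\eta^2\oplus\eta^{-2}.
\]
The characters $\eta$ and $\eta^2$ have the same kernel. Hence the slopes of $V$ are $0,1/2,1/2$.

The group $I_\infty$ permutes the two eigenlines of $P_\infty$ in $\rho$. Some element exchanges them, for otherwise each line would be a representation of $I_\infty$ with Swan conductor $1/2$. In particular $\rho|_{I_\infty}$ is irreducible. Let $h\in\Ad\rho$ act as $1$ on one line and as $-1$ on the other. Then $I_\infty$ acts on $h$ through a character of order $2$. The only such character of $I_\infty$ is $\omega|_{I_\infty}$. So $h$ gives a nonzero vector of $V^{I_\infty}$.

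(c) As $V$ is self-dual, it suffices to show that $V$ has no nonzero invariants over $\overline{\F}_3(x)$. Suppose that it has. The abelian group $\Gal(\overline{\F}_3/\F_3)$ acts on them, and so it has an eigenvector. Since $\rho$ is irreducible, this vector is an isomorphism $\rho\cong\rho\otimes\omega\epsilon$, where $\epsilon$ is a character of $\Gal(\overline{\F}_3/\F_3)$. Determinants show that $\epsilon^2=1$. So $\omega\epsilon$ is the quadratic character of $E_+$ or of $E_-$, and $\rho$ is induced from that field. This contradicts (iv).
\end{proof}

Theorem \ref{thmtower} now gives
\[
A(3)\geq\frac{2}{2\cdot3-3}=\frac23,
\]
and Theorem \ref{thmA3} is proved. For Theorem \ref{thmdense} we use two values of $\ell$ at once.

\begin{prop}\label{propF3}
There is an integer $m\geq1$ with the following property. For all $i,j\geq0$, the field $\F_3(z)$ has an extension $K$ of degree $d=2^i5^jm$, with constant field $\F_3$, such that
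\[
N(K)\geq d/3,\qquad g(K)\leq1+d/2.
\]
\end{prop}

\begin{proof}
For $\ell=2,5$, let $L_\ell/k'$ be the extension obtained in Section \ref{subsectower} from the representation in Proposition \ref{propV}. Let $L=L_2L_5$. The two fields give the same local extension at $\infty$, and $Q$ acts trivially on both. So \eqref{eqninf}--\eqref{eqngamma} remain valid for $L$, and \eqref{eqnNg} holds with $e=3$ and $\gamma\leq1/2$ for every finite extension $K/k'$ inside $L$. It remains to find subfields of the stated degrees.

The group $\Gal(L_\ell/k')$ is an infinite compact $\ell$-adic Lie group, so it has an open pro-$\ell$ subgroup $U_\ell$. View $\Gal(L/k')$ as a subgroup of $\Gal(L_2/k')\times\Gal(L_5/k')$, and let $H$ be its intersection with $U_2\times U_5$. Then $H$ is open in $\Gal(L/k')$, say of index $m$. It is pronilpotent, and hence it is the product $H_2\times H_5$ of its Sylow subgroups. Each $H_\ell$ maps onto an open subgroup of $\Gal(L_\ell/k')$, so it is infinite. An infinite pro-$\ell$ group has open subgroups of every $\ell$-power index. We take for $K$ the fixed field of an open subgroup of index $2^i5^j$ in $H$.
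\end{proof}

Since $\log5/\log2$ is irrational, the ratio of consecutive integers of the form $2^i5^j$ tends to $1$. So for large $n$ we can choose $d$ in Proposition \ref{propF3} with $(2-3\varepsilon)n\leq d\leq2(n-1)$. Then $g(K)\leq n$ and $N(K)\geq(2/3-\varepsilon)n$. This proves Theorem \ref{thmdense}.

\begin{remark}
It is instructive to see how the construction differs from those in \cite{DM13,MXX26}. There each split place imposes a condition on a pro-$p$ group, and one must allow enough ramification for the Golod--Shafarevich inequality to outweigh these conditions. Here the tower is infinite because of a single unipotent block in the inertia at $0$. The splitting at $\infty$ requires no further ramification, because the unknown characters $\mu_a$ in \eqref{eqnVa} do not appear in $V/V^{I_a}$. On the other hand, the cusp form is found by counting, and the proof does not give equations for the curves.
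\end{remark}

\end{document}
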